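\documentclass{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{claim}[theorem]{Claim}
\numberwithin{equation}{section}

\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\ep}{\varepsilon}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cW}{\mathcal{W}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title[Noise sensitivity of polynuclear growth]
{The noise sensitivity threshold for discrete polynuclear growth and
the Airy process}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
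In the discrete polynuclear growth model with exponential weights we
resample each weight with probability $\ep$. We prove that the two height
profiles at time $N$ converge to independent Airy processes if
$\ep N^{1/3}\to\infty$, and to the same Airy process if $\ep N^{1/3}\to0$.
The same holds for the directed landscape and for the endpoint of the
maximal path in the point to line problem. This establishes, for
exponential weights and with no logarithmic loss, the transition predicted
by Ganguly and Hammond.
\end{abstract}

\maketitle

\section{Introduction and results}
\subsection{Discrete polynuclear growth with noise}
The large scale law of several $1+1$ dimensional growth models is now known
in detail. Much less is known about how the interface depends on the
randomness that produced it. In this paper we determine what fraction of the
nucleation events must be changed before the interface loses its memory.

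Let $\omega(x,t)$, $(x,t)\in\mathbb{Z}^2$, $x+t$ even, be independent
exponential random variables with mean $1$. A {\it path} is an integer
sequence with $\pi(\tau+1)-\pi(\tau)=\pm1$ and $\pi(\tau)+\tau$ even. The
{\it last-passage time} is
\[
G((x,s),(y,t))=\max_{\pi(s)=x,\ \pi(t)=y}\ \sum_{s<\tau\le t}\omega(\pi(\tau),\tau),
\]
and the maximizing path is the {\it geodesic}. The function
$h(x,t)=G((0,0),(x,t))$ obeys the {\it discrete polynuclear growth} (PNG) rule
\begin{equation}\label{png}
h(x,t)=\max(h(x-1,t-1),h(x+1,t-1))+\omega(x,t).
\end{equation}
For geometric weights, Johansson \cite{Jo2} proved a functional limit theorem
for this height, extending work of Pr\"ahofer and Spohn \cite{PS}. The limit
is $A(u)-u^2$, where $A$ is the Airy process. Our weights are the $q\to1$
limit of his. Rounding points to the lattice, set
\[
\cL_N(x,s;y,t)=\frac{G((2xN^{2/3},sN),(2yN^{2/3},tN))-2(t-s)N}{2N^{1/3}}
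\]
and $H_N(u)=\cL_N(0,0;u,1)$. By \cite{DV}, $\cL_N$ converges in distribution,
uniformly on compact subsets of $\{s<t\}$, to the {\it directed landscape}
$\cL$ of \cite{DOV}, which is continuous. In particular
$H_N(u)\to A(u)-u^2$.

Let $\omega^\ep$ be obtained from $\omega$ by replacing each weight,
independently with probability $\ep$, by an independent copy. A superscript
$\ep$ indicates a quantity computed from $\omega^\ep$. Our main result is the
following.

\begin{theorem}\label{T1}
Let $\ep=\ep_N\in[0,1]$.

(i) If $N^{1/3}\ep_N\to0$, then $(\cL_N,\cL_N^\ep)$ converges in distribution
to $(\cL,\cL)$.

(ii) If $N^{1/3}\ep_N\to\infty$, then $(\cL_N,\cL_N^\ep)$ converges in
distribution to a pair of independent directed landscapes. In particular
$H_N(u)+u^2$ and $H_N^\ep(u)+u^2$ converge to independent Airy processes.
\end{theorem}

Part (i) is an easy and well known consequence of the Poincar\'e inequality.
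The content of the theorem is part (ii). It is deduced from a statement about
a single passage time, which also shows that the transition is not abrupt.

\begin{theorem}\label{T2}
Let $G_N=G((0,0),(y_N,N))$ with $y_N=O(N^{2/3})$, and let $\varphi_N(s)$ be
the correlation of $G_N$ and $G_N^\ep$ for $\ep=sN^{-1/3}$. Then
\begin{equation}\label{main}
\lim_{s\to\infty}\limsup_{N\to\infty}\varphi_N(s)=0.
\end{equation}
Furthermore, there is a $C$ such that for every $s>0$,
\[
e^{-Cs}\le\liminf_{N\to\infty}\varphi_N(s)\le\limsup_{N\to\infty}\varphi_N(s)<1.
\]
\end{theorem}

The point to line passage time and the transversal position of its endpoint
were studied in \cite{Jo2}. They have the same threshold.

\begin{corollary}\label{C3}
Let $M_N$ be the maximum of $H_N$ and $K_N$ the first point where it is
attained. If $N^{1/3}\ep_N\to\infty$, then $(M_N,K_N)$ and
$(M_N^\ep,K_N^\ep)$ converge jointly to independent copies of the maximum and
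the maximizer of $A(u)-u^2$. If $N^{1/3}\ep_N\to0$, their difference tends to
zero in probability.
\end{corollary}

Noise sensitivity was introduced by Benjamini, Kalai and Schramm \cite{BKS},
and its threshold for critical planar percolation was found by Garban, Pete
and Schramm \cite{GPS}. In last-passage percolation, Chatterjee \cite{Ch}
showed that a small variance forces the geodesics of $\omega$ and
$\omega^\ep$ to have small overlap. Ganguly and Hammond \cite{GH} located this
transition of the overlap at $N^{-1/3}$ in the Brownian model, up to a
subpolynomial factor, and predicted that the passage times decorrelate at the
same point. See \cite{ADS} for general weights. Small overlap does not by
itself give small correlation, since the covariance is the integral of the
overlap over all larger noise levels. Noise sensitivity of passage times has
been proved for geometric weights in \cite{AHS} by the hypercontractive
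method of \cite{BKS}, which does not reach noise of size a negative power of
$N$. Related results are the black noise property of $\cL$, \cite{HP}, and
temperature chaos for polymers, \cite{GGH}. To our knowledge Theorem
\ref{T1}(ii) was not known for any $\ep_N\le N^{-c}$, $c>0$. We treat only
exponential weights and the KPZ window around the time axis, and we obtain no
useful rate in (\ref{main}).

\subsection{A differential inequality}
For a suitable observable, whose covariance under noise is $\cC(\ep)$, we
prove
\begin{equation}\label{heur}
\cC(\ep)\le-C_\eta\,\ep\,\cC'(\ep)+\eta\,\cC(0),\qquad \ep\gg N^{-1/3},
\end{equation}
for every $\eta>0$. Integration against $d\ep/\ep$ then shows that $\cC$
decays. The use of the integrability of $\cC'$ over many scales is borrowed
from the treatment of percolation by Tassion and Vanneuville \cite{TV}. Their
argument rests on quasi-multiplicativity for the two coupled configurations,
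which we avoid as follows.

We cut time into slabs of length $r$ and, after each slab, average over the
future. The covariance is then controlled by the probability that two paths
with a common past and independent futures pass within $r^{2/3}$ of each
other. This is an exit problem for a random walk in a wedge of angle
$2\pi/3$. (Two maximizers with a common Brownian part also occur in
\cite{QS}.) Its exponent is exactly critical: at every scale $r$ the resulting
bound has the order of the variance, even without noise. Hence all error terms
can be estimated without noise, where the profiles are random walks. The main
term is converted into an overlap, and so into $-\cC'$. This needs stability
of geodesics under noise $sr^{-1/3}$ with $s$ a small {\it constant}. We prove
it with the division into twin peaks and slender excursions used in
\cite{GH}, combined with a smoothing of the geodesic that removes the
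subpolynomial loss.

Sect.~2 collects the estimates that we quote. Stability of geodesics is proved
in sect.~3, and the wedge problem is treated in sect.~4. These are combined in
sect.~5 to give (\ref{heur}) for a very wide stationary system. In sect.~6 we
return to point to point passage times.

\section{Preliminary estimates}
The letters $c,C$ denote positive constants which may change from line to
line.

\subsection{Last-passage times}
Put $\mu(x,t)=t+\sqrt{t^2-x^2}$. This function is concave, homogeneous and at
most $2t-x^2/2t$.

\begin{proposition}\label{Plpp}
(a) If $I,I'$ are intervals of length $m^{2/3}$, then for $\lambda>0$,
\[
\PP[\max|G((x,0),(y,m))-\mu(y-x,m)|>\lambda m^{1/3}]\le Ce^{-c\lambda},
\]
where the maximum is over $x\in I$, $y\in I'$ with $|y-x|\le m/2$.

(b) If $m$ is large and $|y|\le m/2$, then
$\E\,G((0,0),(y,m))\le\mu(y,m)-cm^{1/3}$.
\end{proposition}

Part (a) is contained in \cite[Theorems 4.1 and 4.2]{BGZ}. Part (b) follows
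from (a) and the Tracy--Widom limit, \cite{Jo1}, \cite{EK}, whose mean is
negative. Without any restriction on the slope we have
\begin{equation}\label{allslopes}
\PP\Big[\max_{x\in I,y\in I'}\Big(G((x,0),(y,m))-2m+\frac{(y-x)^2}{4m}\Big)
>\lambda m^{1/3}\Big]\le Ce^{-c\lambda}.
\end{equation}
Indeed, for $|y-x|>m/2$ the passage time is dominated by that of the
stationary model \cite{BCS} with characteristic slope $\pm1/2$. This is a sum
of two Gamma variables with total mean at most $2m-(y-x)^2/4m-cm$, and
Chernoff's bound applies.

A {\it Laplace walk} is a two-sided random walk, indexed by the even or by the
odd integers, whose steps are differences of two independent exponential
variables with mean $2$. A Laplace walk is preserved in law, up to an additive
constant, by (\ref{png}). From now on $h$ denotes the resulting {\it
stationary field}, defined for all times with $h(0,0)=0$. The {\it backward
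geodesic} from $(x,t)$ steps to the larger of $h(x\pm1,t-1)$ and continues in
the same way. Backward geodesics merge when they meet. They, and the weights,
are functions of the increments of $h$.

\begin{proposition}\label{Pstat}
(a) The variables $\omega^*(x,s)=\min(h(x-1,s+1),h(x+1,s+1))-h(x,s)$, $s<t$,
are independent exponentials with mean $1$, independent of the increments of
$h(\cdot,t)$. Thus $-h$ with time reversed is again a stationary field.

(b) The probability that the backward geodesic from $(x,t)$ deviates from $x$
by more than $km^{2/3}$ during $[t-m,t]$ is at most $Ce^{-ck}$.

(c) For every $\eta>0$ there is a $\theta\in(0,1/2)$ such that for large even
$r$, with probability at least $1-\eta$, the backward geodesic from $(0,r)$
and the geodesic from $(0,0)$ to $(0,r)$ agree during $[r-\theta r,r]$.
\end{proposition}

Part (a) is the Burke property, \cite{BCS}. Part (b) is a weak form of the
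exit point and localization bounds in \cite{EJS}, \cite{BGZ}, \cite{BF}, and
(c) is the qualitative form of the main theorem of \cite{BF}. By planarity,
the bound in (b) also holds for the geodesic from $(x,t-m)$ to $(x,t)$. A
Laplace walk oscillates by more than $\lambda\sqrt n$ in $n$ steps with
probability at most $Ce^{-c\lambda}$. Using this, Proposition \ref{Plpp}(a)
and (\ref{allslopes}), and summing over intervals of starting points, we get
for even $m$
\begin{equation}\label{stattail}
\PP\big[\max_{|y-x|\le m^{2/3}}|h(y,t)-h(x,t-m)-2m|>\lambda m^{1/3}\big]\le Ce^{-c\lambda}.
\end{equation}

\subsection{The noise seminorm}
Let $F\in L^2$ depend on finitely many weights, and possibly on further
variables which are not resampled. Let $F=\sum_SF_S$ be its Hoeffding
decomposition. Here $F_S$ involves only the weights at the sites in $S$ and
has mean zero in each of them. Put
\[
\|F\|_\ep^2=\E[FF^\ep]=\sum_S(1-\ep)^{|S|}\E[F_S^2].
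\]
This is a Hilbert seminorm. It decreases in $\ep$, it is at most the $L^2$
norm, and it does not increase when some of the weights are averaged out. If
$0\le F\le F'$, then $\|F\|_\ep\le\|F'\|_\ep$. Write $\partial_z$ for the
derivative in $\omega(z)$. The Poincar\'e inequality for the exponential law
gives, for Lipschitz $F$,
\begin{equation}\label{poinc}
\E(F-F^\ep)^2\le2\ep\sum_S|S|\,\E[F_S^2]\le8\ep\sum_z\E(\partial_zF)^2 .
\end{equation}
The next lemma is a version of the covariance formulas of \cite{Ch},
\cite{ADS}.

\begin{lemma}\label{Lder}
Let $F$ be an average of functions which, in each single weight, have the form
$\mathrm{const}+(\omega(z)-k)^+$ with $k\in[0,\infty]$. Then
$-\frac d{d\ep}\|F\|_\ep^2\ge\sum_z\|\partial_zF\|_\ep^2$.
\end{lemma}

\begin{proof}
The left side is the sum over $z$ of the expected covariance, in the variable
$\omega(z)$, of two copies of $F$ that share $\omega(z)$ and have all other
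weights subject to noise. For $k\le k'$,
\[
\Cov((\omega-k)^+,(\omega-k')^+)=e^{-k'}(2+k'-k)-e^{-k-k'}\ge\PP[\omega>k,\ \omega>k'].
\]
So the term $z$ is at least
$\sum_S(1-\ep)^{|S\setminus\{z\}|}\E(\partial_zF)_S^2\ge\|\partial_zF\|^2_\ep$.
\end{proof}

\subsection{Random walks in a wedge}
Let $\xi,\zeta,\tilde\zeta$ be independent Laplace walks started at $0$. Let
$a(v,m)$ be the probability that $\xi+\zeta$ and $\xi+\tilde\zeta$ both stay
below $v$ for $m$ steps.

\begin{lemma}\label{Lcone}
For $v,m\ge1$ we have $a(v,m)\le C(v^2/m)^{3/4}$. Also,
$\liminf_{m\to\infty}m^{3/4}a(v,m)\ge cv^{3/2}$.
\end{lemma}

\begin{proof}
The two walks have correlation $1/2$, so after a linear change of variables we
have an uncorrelated walk in a wedge of angle $2\pi/3$. Denisov and Wachtel
\cite{DW} prove that $m^{3/4}a(v,m)$ has a limit, which is comparable to
$v^{3/2}$. They also prove that the endpoint of the conditioned walk, divided
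by $\sqrt m$, has a limit law with positive density on the wedge. Hence, with
probability at least $cv^{-3/2}$, both walks stay below $1$ for
$\lceil v^2\rceil$ steps and end below $1-v$. This gives
$cv^{-3/2}a(v,m)\le a(1,m+\lceil v^2\rceil)\le Cm^{-3/4}$.
\end{proof}

\section{Stability of geodesics}
\subsection{Near maxima}
The first lemma needs no information about the function $g$. The hazard rate
argument is familiar from anti-concentration bounds for maxima, compare
\cite{CCK}.

\begin{lemma}\label{Ltwin}
Let $\xi$ be a Laplace walk. Let $g$ be independent of $\xi$ and equal to
$-\infty$ outside a finite nonempty set, and let $x^*$ maximize $\xi+g$. Let
$w$ be large, $R\ge w$, $u>0$ and $1\le\Lambda\le\sqrt w/30$. The probability
that $|x^*|\le R$ and that $\xi+g$ comes within $u$ of its maximum at some $x$
with $|x-x^*|>w$ is at most
\[
C\big(\Lambda u/\sqrt w+(R/w)e^{-c\Lambda}\big).
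\]
\end{lemma}

\begin{proof}
Put $q=[w/6]$ and divide the sites into groups of $q$ consecutive sites. Fix a
group $P$. Consider the $q$ steps ending at its first site and the $q$ steps
starting at its last site. Call a site {\it far} if it does not lie strictly
between the two outer ends of these steps. Let $V$ be the maximum of $\xi+g$
over $P$ minus its maximum over the far sites. The event in the lemma, with
$x^*\in P$, implies $0\le V\le u$.

Each step is a difference of two exponentials. Let $\Gamma$ and $\Gamma'$ be
the sums of those with a plus sign in the left and in the right $q$ steps.
Condition on $\Sigma=\Gamma+\Gamma'$, on the proportions within each sum, and
on all other variables. Then $\Gamma/\Sigma$ has the Beta$(q,q)$ law and
$V=\Gamma+\mathrm{const}$. On $(0,\frac12+2\Lambda/\sqrt q]$ the logarithmic
derivative of the Beta density is at least $-C\Lambda\sqrt q$. Hence, if
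$\Sigma\ge q$, the hazard rate of $\Gamma$ is at most $C\Lambda/\sqrt q$ as
long as $\Gamma/\Sigma\le\frac12+\Lambda/\sqrt q$. These two conditions fail
with probability at most $Ce^{-c\Lambda}$. Therefore
\[
\PP[0\le V\le u]\le C\Lambda uq^{-1/2}\,\PP[V\ge0]+Ce^{-c\Lambda}.
\]
If $V\ge0$ then $x^*$ is not far, and this happens for at most three groups.
Now sum over the groups that meet $[-R,R]$.
\end{proof}

\subsection{Detours}
Fix a time $r$, a nonempty set $K\subset[-r^{2/3},r^{2/3}]$ of sites at time
$r$, and $\tau\in[1,r]$. To a path on $[0,r]$ ending in $K$ we give the weight
\[
\cW(\pi)=h(\pi(0),0)+\sum_{s=1}^r\omega(\pi(s),s).
\]
Let $\gamma$ be the maximizing path. It is one of the backward geodesics from
$K$. We call $\pi$ a {\it detour} from a path $\sigma$ if the times at which
they differ form an interval containing $\tau$. The number of these times is
denoted $\ell(\pi,\sigma)$.

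\begin{lemma}\label{Ldetour}
For every $\eta>0$ there is a $B$ such that the following holds for large $r$,
uniformly in $K$ and $\tau$, with $\kappa=Br^{1/3}$. With probability at least
$1-\eta$, every detour $\pi$ from $\gamma$ satisfies
$\cW(\gamma)-\cW(\pi)\ge\sqrt{\ell(\pi,\gamma)/\kappa}$.
\end{lemma}

We need a bound for paths in a narrow tube.

\begin{claim}\label{Ctube}
There is a $\delta_0>0$ with the following property. Let $n$ be large,
$w=\delta_0n^{2/3}$, $|y_0-x_0|\le n/4$, and let $Y$ be the maximum of
$G((x,0),(y,n))-\mu(y-x,n)$ over $|x-x_0|,|y-y_0|\le w$. Then
$\E Y\le-cn^{1/3}$ and $\Var Y\le Cn^{2/3}$.
\end{claim}

\begin{proof}
The variance bound follows from Proposition \ref{Plpp}(a). Put
$n'=\lceil(2w)^{3/2}\rceil$. Let $z^-,z^+$ be lattice points at times $-n'$
and $n+n'$ closest to the line through $(x_0,0)$ and $(y_0,n)$. For $z=(x,0)$
and $z'=(y,n)$,
\[
G(z,z')\le G(z^-,z^+)-G(z^-,z)-G(z',z^+).
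\]
By Taylor's formula, in which the linear terms cancel, $\mu(z^+-z^-)$ exceeds
$\mu(z-z^-)+\mu(z'-z)+\mu(z^+-z')$ by at most $Cw^2/n'\le C{n'}^{1/3}$. Apply
Proposition \ref{Plpp}(b) to the first passage time on the right and part (a)
to the other two. We get $\E Y\le-cn^{1/3}+C{n'}^{1/3}$, and it remains to
take $\delta_0$ small.
\end{proof}

\begin{proof}[Proof of Lemma \ref{Ldetour}]
Let $z$ be a site at time $\tau$. Given all other variables, $z$ lies on
$\gamma$ exactly when $\omega(z)$ exceeds a threshold $k\ge0$, and then every
path avoiding $z$ loses at least $\omega(z)-k$. This excess is exponential.
Summing over $z$, the probability that some detour loses less than $u$ is at
most $u$. This takes care of $\ell\le r^{1/4}$, for which
$\sqrt{\ell/\kappa}\to0$.

Now let $m<\ell\le2m$, where $m\in[r^{1/4}/2,r]$ is a power of $2$. Put
\[
\vartheta=m^{1/3}/\kappa=B^{-1}(m/r)^{1/3},\qquad u=\sqrt{2\vartheta}\,m^{1/3}.
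\]
We will show that a detour of this length losing less than $u$ exists with
probability at most $C\vartheta^{1/20}$. The sum over $m$ is at most
$CB^{-1/20}$, which proves the lemma.

Note that $r/m\le\vartheta^{-3}$, and that $1/\vartheta\le m^2$ for large $r$.
Put
\[
k=\lceil\vartheta^{-1/20}\rceil,\quad n=[m/4k],\quad w=\delta_0n^{2/3},\quad
R=r^{2/3}/\vartheta,
\]
so that $n\ge m^{4/5}$. The detour avoids $\gamma$ throughout $[\tau-kn,\tau]$
or throughout $[\tau,\tau+kn]$. Fix one of these intervals and divide it at
the times $s_j=s_0+jn$, $0\le j\le k$. Consider the conditions
\begin{equation}\label{reg}
|\gamma(s_j)|\le R,\qquad|\gamma(s_{j+1})-\gamma(s_j)|\le n/4\quad\text{for all }j.
\end{equation}
They fail with probability at most $Ce^{-c/\vartheta}+CkRe^{-cn^{1/3}}\le
C\vartheta$. This follows from Proposition \ref{Pstat}(b), using planarity for
the first condition and a union bound over $\gamma(s_{j+1})$ for the second.

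Suppose first that $|\pi(s_j)-\gamma(s_j)|>w$ for some $j$. Apply Lemma
\ref{Ltwin} with $\xi=h(\cdot,s_j)$, with $g$ the weight of the best
continuation to $K$, and with $\Lambda=\vartheta^{-1/20}$. Since
$u/\sqrt w\le C\vartheta^{1/2}k^{1/3}$ and $R/w\le C\vartheta^{-4}$, the
probability of this case, summed over $j$, is at most $C\vartheta^{1/3}$.

Suppose next that $|\pi(s_j)-\gamma(s_j)|\le w$ for all $j$. Let $Z(\pi)$ be
the sum of the weights on $\pi$ during $(s_0,s_k]$, minus
$\mu(\pi(s_k)-\pi(s_0),kn)$. This part of $\pi$ is within $u$ of being optimal
between its endpoints, for otherwise $\gamma$ could be improved on.
Proposition \ref{Plpp}(a) and a union bound over $C\vartheta^{-6}$ pairs of
intervals show that, outside an event of probability $C\vartheta$, every such
detour has
\begin{equation}\label{low}
Z(\pi)\ge-\vartheta^{-1/100}m^{1/3}-u.
\end{equation}

On the other hand, fix a path $\sigma$ satisfying (\ref{reg}). Let $Z_\sigma$
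be the maximum of $Z$ over the paths that avoid $\sigma$ during $[s_0,s_k]$
and are within $w$ of it at all times $s_j$. This is an increasing function of
the weights off $\sigma$, while the event $\{\gamma=\sigma\}$ is decreasing in
them. By Harris' inequality, conditioning on $\gamma=\sigma$ makes $Z_\sigma$
stochastically smaller. Since $\mu$ is superadditive, $Z_\sigma$ is bounded by
a sum of $k$ independent variables as in Claim \ref{Ctube}. Chebyshev's
inequality gives
\[
\PP[Z_\sigma\ge-ckn^{1/3}\mid\gamma=\sigma]\le C/k\le C\vartheta^{1/20}.
\]
As $kn^{1/3}\ge c\vartheta^{-1/30}m^{1/3}$, the inequality
$Z_\gamma<-ckn^{1/3}$ contradicts (\ref{low}) when $B$ is large. This proves
the required bound.
\end{proof}

\subsection{Stability under noise}

\begin{proposition}\label{Plocal}
For every $\eta>0$ there are $\theta,\delta\in(0,1/2)$ and $s>0$ such that the
following holds for large even $r$ and all $\tau\in[r-\theta r,r-\theta r/2]$.
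Let $Y$ be the position at time $\tau$ of the geodesic from $(0,0)$ to
$(0,r)$.

(a) With probability at least $1-\eta$, all backward geodesics from $(x,r)$,
$|x|\le\delta r^{2/3}$, pass through $(Y,\tau)$.

(b) If $\ep\le sr^{-1/3}$, then $\PP[Y\ne Y^\ep]\le\eta$.
\end{proposition}

\begin{proof}
Take $\theta$ from Proposition \ref{Pstat}(c) and $B$ from Lemma
\ref{Ldetour}, both with $\eta/4$ in place of $\eta$.

(a) Let $K$ consist of the sites with $|x|\le\delta r^{2/3}$. A backward
geodesic from $K$ which differs from $\gamma$ at time $\tau$ is a detour with
$\ell\ge\theta r/2$. It loses at most the oscillation of $h(\cdot,r)$ on $K$.
For small $\delta$ this oscillation is less than $(\theta/2B)^{1/2}r^{1/3}$
with probability at least $1-\eta/4$. So with probability at least $1-\eta/2$
all backward geodesics from $K$ agree at time $\tau$. Now use Proposition
\ref{Pstat}(c).

(b) Let $K=\{0\}$. Apply the noise at times $1,\dots,r$ and keep $h(\cdot,0)$
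fixed. For a site $y$ at time $\tau$, let $\Psi_y$ be the truncation to
$[0,1]$ of
\[
\max_{\sigma:\,\sigma(\tau)=y}\ \min_{\pi\text{ detour from }\sigma}\
\frac{\cW(\sigma)-\cW(\pi)}{\sqrt{\ell(\pi,\sigma)/\kappa}}.
\]
Each quotient is an affine function of $\omega$ whose gradient has squared
norm at most $2\kappa$. If $\gamma(\tau)\ne y=\sigma(\tau)$, replace $\sigma$
by $\gamma$ on the maximal interval around $\tau$ on which they differ. This
gives a detour with $\cW(\pi)\ge\cW(\sigma)$. Hence $\Psi_y=0$ unless
$y=\gamma(\tau)$, and therefore $\sum_y|\nabla\Psi_y|^2\le2\kappa$ almost
everywhere. By (\ref{poinc}),
\[
\sum_y\E(\Psi_y-\Psi_y^\ep)^2\le16\ep\kappa.
\]
On the event in Lemma \ref{Ldetour} we have $\Psi_{\gamma(\tau)}=1$, whereas
$\Psi^\ep_{\gamma(\tau)}=0$ if $\gamma^\ep(\tau)\ne\gamma(\tau)$. Thus
$\PP[\gamma(\tau)\ne\gamma^\ep(\tau)]\le\eta/4+16Bs$. Take $s=\eta/64B$ and
apply Proposition \ref{Pstat}(c) to both $\omega$ and $\omega^\ep$.
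\end{proof}

\section{Two futures with a common past}
Let $t$ be even, $r\ge8$ a power of $8$, $d=r^{2/3}$, and $L$ a multiple of
$d$. Put $x_i=id$ and $J_i=[x_i-d/2,x_i+d/2)$. In this section $|x_i|\le L$.
Let $g,\tilde g$ be Laplace walks on the odd integers, independent of each
other and of $h$. They represent two futures. Let $x^*$ be the maximizer over
the even $x\in[-L,L]$ of
\[
V(x)=h(x,t)+\max(g(x-1),g(x+1)),
\]
and set $p(J)=\PP[x^*\in J\mid h]$ and $P_i=p(J_i)$. We will show that
$\E P_i^2$ is at most of the order
\begin{equation}\label{alpha}
\alpha_i=\Big(\frac dL\Big)^{3/4}\Big(\frac d{d+L-|x_i|}\Big)^{3/4},
\qquad\text{where}\quad\sum_i\alpha_i\le C\Big(\frac dL\Big)^{1/2},
\end{equation}
and that local events which are unlikely contribute little to it.

We write $\osc$ for the oscillation of $h(\cdot,t)$, $g$ or $\tilde g$ on
$|x-x_i|\le d+1$. For $\lambda\ge1$ let $\cA_i$ be the event that
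\[
h(x,t)+\beta(x+1)\le h(x_i,t)+\beta(x_i+1)+2\lambda\sqrt d+\osc h+\osc\beta
\]
for all even $x\in[-L,L]$, for both $\beta=g$ and $\beta=\tilde g$. For
$k\ge2$, an event is {\it $k$-local} at $i$ if it is determined by the
increments of $h$ in the box $\{|x-x_i|\le kd,\ t-r\le s\le t\}$, the
increments of $g,\tilde g$ in $|x-x_i|\le kd$, and variables independent of
$(h,g,\tilde g)$.

\begin{lemma}\label{Ltilt}
If $\cB$ is $k$-local at $i$, then
$\PP[\cA_i\cap\cB]\le C\lambda^3k^2\,\PP[\cB]^{1/3}\alpha_i$.
\end{lemma}

\begin{proof}
Suppose first that $\cB'$ is determined by the increments of $h(x,t)$,
$g(x+1)$, $\tilde g(x+1)$ for even $x$ with $|x-x_i|\le md$, $m\ge2$, and by
variables independent of all increments of these three walks. Let $O$ be the
sum of their oscillations on this interval. Given these data, $\cA_i$ forces
two walks as in Lemma \ref{Lcone} to stay below $v=2\lambda\sqrt d+2O$, for
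$(L-x_i-md)^+/2$ steps to the right and for $(L+x_i-md)^+/2$ steps to the
left. This has conditional probability at most
$C((v^2+md)/d)^{3/2}\alpha_i$. Since $\E O^6\le C(md)^3$, the Cauchy--Schwarz
inequality gives
\begin{equation}\label{tilt1}
\PP[\cA_i\cap\cB']\le C\lambda^3m^{3/2}\,\PP[\cB']^{1/2}\alpha_i.
\end{equation}

By Proposition \ref{Pstat}(a), $h(x,s)$ for $s\le t$ is the minimum over $y$
of $h(y,t)$ minus a last-passage time of $\omega^*$ from $(x,s)$ to $(y,t)$.
Let $h_m$ be defined in the same way with $y$ restricted to $|y-x_i|\le md$.
Events determined by the increments of $h_m$ are covered by (\ref{tilt1}). For
$m\ge4k$ we have $h_m=h$ on the box, except with probability $Ce^{-cm}$. To see
this, apply Proposition \ref{Pstat}(b) to the reversed field at the two points
$(x_i\pm md/2,t-r)$ and use planarity.

Let $\cB_m$ be the event $\cB$ computed from $h_m$, and let $\cB'_m$ be the
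event that $h_m\ne h_{2m}$ somewhere in the box. Then
$\PP[\cB_m]\le\PP[\cB]+Ce^{-cm}$, $\PP[\cB_m']\le Ce^{-cm}$, and
\[
\cB\subseteq\cB_m\cup\bigcup_{j\ge0}\cB'_{2^jm}.
\]
Apply (\ref{tilt1}) to each of these events, with$m=\lceil4k+C\log(1/\PP[\cB])\rceil$.
\end{proof}

Next we separate the increments of $g$ near $x_i$ from the rest. Let $F_i$ be
the conditional probability, given $h$, that for even $x\in[-L,L]$,
\begin{equation}\label{outer}
\begin{aligned}
V(x)&\le h(x_i-d,t)+g(x_i-d-1)+2\lambda\sqrt d&&\text{if }x<x_i-d,\\
V(x)&\le h(x_i+d,t)+g(x_i+d+1)+2\lambda\sqrt d&&\text{if }x>x_i+d.
\end{aligned}
\end{equation}

\begin{lemma}\label{Louter}
(a) If $\cB$ is $k$-local at $i$ and does not involve $g,\tilde g$, then
\[
\E[P_i^2\,1_\cB]\le Ck^2\PP[\cB]^{1/3}\alpha_i,\qquad
\E[F_i^2\,1_\cB]\le C\lambda^3k^2\PP[\cB]^{1/3}\alpha_i.
\]
(b) $\|P_i\|_\ep^2\le2\|F_i\|_\ep^2+Ce^{-c\lambda}\alpha_i$.

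(c) Let $0<\delta<1/2$ and $I_i=[x_i-\delta d,x_i+\delta d]$. There is a
$c_0=c_0(\lambda,\delta)>0$ such that, for large $r$, we have $p(I_i)\ge c_0F_i$
whenever $\osc h\le\lambda\sqrt d$.
\end{lemma}

\begin{proof}
The square of a conditional probability given $h$ is the conditional
probability that the event occurs for both $g$ and $\tilde g$. If $x^*\in J_i$
for both, then $\cA_i$ occurs with $\lambda=1$. If (\ref{outer}) holds for
both, then $\cA_i$ occurs. So (a) follows from Lemma \ref{Ltilt}.

If $x^*\in J_i$ and $\osc h,\osc g\le\lambda\sqrt d$, then (\ref{outer})
holds. Hence $P_i\le F_i+Q_i$, where $Q_i$ is the conditional probability that
$x^*\in J_i$ and one of the oscillations is larger. The latter event is
$2$-local and has probability at most $Ce^{-c\lambda}$. By Lemma \ref{Ltilt},
$\E Q_i^2\le Ce^{-c\lambda}\alpha_i$. This gives (b).

For (c), consider the event that $g(x_i+1)\ge g(x)+4\lambda\sqrt d$ for all
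odd $x$ with $\delta d-1\le|x-x_i|\le d+1$. By Donsker's theorem its
probability is at least some $c_0>0$, and it is independent of (\ref{outer})
given $h$. If both events occur and $\osc h\le\lambda\sqrt d$, then $V(x_i)$
exceeds $V(x)$ for every $x\in[-L,L]\setminus I_i$.
\end{proof}

\section{A differential inequality}
\subsection{A wide stationary system}
Let $N$ be even, let $f=h(\cdot,0)$, and let $b$ be an independent Laplace
walk on the odd integers. Define
\[
U_{f,b}=\max_{\pi:\,|\pi(N+1)|\le L}\Big(f(\pi(0))+\sum_{s=1}^N\omega(\pi(s),s)+b(\pi(N+1))\Big),
\]
and let $\gamma$ be the maximizing path. Let $\Phi$ be the average of
$U_{f,b}$ over $b$. The noise acts on the weights at times $1,\dots,N$ and not
on $f$. Put
\[
\cC(\ep)=\|\Phi-\E[\Phi\mid f]\|_\ep^2 .
\]
We let $L\to\infty$ through the factorials {\it before} $N\to\infty$. The
symbols $o$ and $O$ in this section refer to $L\to\infty$ with $N$ fixed, and
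they are uniform in $\ep$.

\begin{proposition}\label{Pwide}
For every $\eta>0$ there is a $K$ such that
\[
\limsup_{N\to\infty}\ \limsup_{L\to\infty}\ \frac{\cC(KN^{-1/3})}{NL^{-1/2}}\le\eta .
\]
\end{proposition}

Let $\cF_t$ be generated by the field $h$ up to time $t$, and put
$\Phi_t=\E[\Phi\mid\cF_t]$. Let $r\le N$ be a power of $8$ and let $t$ run
through the positive numbers among $N,N-r,N-2r,\dots$. By orthogonality,
\[
\cC=\sum_t\cC_t,\qquad\cC_t(\ep)=\|\Phi_t-\Phi_{\max(t-r,0)}\|_\ep^2.
\]

Fix $t$. Run the rule (\ref{png}) backward in time from the whole walk $b$,
and let $g$ be the result at time $t+1$. It is a Laplace walk independent of
$\cF_t$, and we use it in the definitions of sect.~4. The best weight of an
admissible path through $(x,t)$ is at most $V(x)$. It equals $V(x)$ if
$|x|\le L-N-1$, and there is no such path if $|x|>L+N+1$. Let {\it Edge} be
the event that the maximizer of $V$ over $|x|\le L+N+1$ has $|x|>L-N-1$.
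Outside Edge we have $\gamma(t)=x^*$.

Put $e=\PP[\text{Edge}\mid\cF_t]$. Each of the $O(1)$ sites in the edge zone
is the maximizer for two independent futures with probability $O(L^{-3/4})$.
This follows from Lemma \ref{Lcone}, applied on the long side after
conditioning on the adjacent steps. Hence
\begin{equation}\label{edge}
\E[e^2]=O(L^{-3/4}).
\end{equation}

\subsection{The covariance produced in one slab}

\begin{lemma}\label{Lup}
For every integer $k_0\ge1$,
\[
\cC_t(\ep)\le Cr^{2/3}\Big(k_0^4\sum_i\|P_i\|_\ep^2+e^{-ck_0}(d/L)^{1/2}\Big)+o(L^{-1/2}).
\]
\end{lemma}

\begin{proof}
For $i\in\mathbb{Z}$ let $B_i$ be the set of sites $(x,s)$ with $x\in J_i$ and
$\max(t-r,0)<s\le t$. A superscript $(i)$ indicates that the weights in $B_i$
are replaced by independent copies. Let $\Delta_i$ be $\Phi_t$ minus its
average over the weights in $B_i$. Every set $S$ that contributes to $\cC_t$
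meets some $B_i$, so $\cC_t\le\sum_i\|\Delta_i\|_\ep^2$. Let the noise act on
the copies too, and put $X_i=(\Phi_t-\Phi_t^{(i)})^+$. Exchanging the weights
in $B_i$ with their copies preserves the seminorm, and $\Delta_i$ is an
average of $\Phi_t-\Phi_t^{(i)}$. Hence $\|\Delta_i\|_\ep\le2\|X_i\|_\ep$.

Put $\delta_i(x)=(h(x,t)-h^{(i)}(x,t))^+$ and
$\delta_{il}=\max_{x\in J_l}\delta_i(x)$. Using the point $\gamma(t)$ also in
the modified environment, we find
\[
X_i\le\E[\delta_i(\gamma(t))\mid\cF_t,h^{(i)}]\le\sum_lP_l\,\delta_{il}+E_i,
\]
where $E_i$ is the contribution of Edge. Now $\delta_i(x)$ is at most the
weight collected in $B_i$ by the backward geodesic from $(x,t)$. Therefore
$\sum_iE_i\le r\omega_{\max}e$, where $\omega_{\max}$ is the largest of $O(L)$
weights. By (\ref{edge}), $\sum_i\E E_i^2=O(L^{-3/4}\log^2L)$.

Let $h^{(i),k}(x,t)$, $x\in J_l$, be computed from $h(\cdot,t-r)$ and the
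modified weights, using only paths that stay within $kd$ of $x_l$. Thus
$h^{(i),k}\le h^{(i)}$. Let $\cD_k(i,l)$ be the event that either some
backward geodesic from $J_l$ moves further than $kd$ from $x_l$ during
$[t-r,t]$, or
\[
\max_{x\in J_l}\big(h(x,t)-h^{(i),k}(x,t)\big)>kr^{1/3}.
\]
This event is $(k+1)$-local at $l$. Both $h$ and $h^{(i)}$ are stationary
fields, and they agree at time $t-r$. So Proposition \ref{Pstat}(b) and
(\ref{stattail}) give $\PP[\cD_k(i,l)]\le Ce^{-ck}$. Outside $\cD_k(i,l)$ we
have $\delta_{il}\le kr^{1/3}$, and $\delta_{il}=0$ if $|i-l|>k$. Looking at
the first $k\ge k_0$ for which $\cD_k(i,l)$ fails, we obtain
\[
r^{-1/3}\delta_{il}\le k_01_{|i-l|\le k_0}+\sum_{k\ge k_0}(k+1)1_{|i-l|\le k+1}1_{\cD_k(i,l)}.
\]
By Lemma \ref{Louter}(a),
$\|P_l1_{\cD_k(i,l)}\|_\ep^2\le Ce^{-ck}\alpha_l$. Minkowski's inequality now
gives
\[
\Big(\sum_i\|X_i\|_\ep^2\Big)^{1/2}\le
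3k_0^2r^{1/3}\Big(\sum_l\|P_l\|_\ep^2\Big)^{1/2}
+Cr^{1/3}e^{-ck_0}\Big(\sum_l\alpha_l\Big)^{1/2}+o(L^{-1/4}),
\]
and the lemma follows from (\ref{alpha}).
\end{proof}

Take $k_0=1$ and use $\E P_i^2\le C\alpha_i$ and $r^{2/3}d^{1/2}=r$. This
gives
\begin{equation}\label{crit}
\cC_t(0)\le CrL^{-1/2}+o(L^{-1/2}),\qquad\cC(0)\le CNL^{-1/2}+o(L^{-1/2}).
\end{equation}
The second bound does not depend on $r$. This is the criticality mentioned in
the introduction.

\subsection{Overlap}

\begin{lemma}\label{Llow}
For every $\eta>0$ there are $s,C_\eta>0$ such that for large $r$, $t\ge r$
and $\ep\le sr^{-1/3}$,
\[
\sum_i\|P_i\|_\ep^2\le\frac{C_\eta}r\sum_{t-r<\tau\le t}\sum_y\|\partial_{(y,\tau)}\Phi\|_\ep^2
+\eta(d/L)^{1/2}+o(L^{-1/2}).
\]
\end{lemma}

\begin{proof}
We will choose $\lambda$ large, then $k$ large, and then $\eta_1$ small. Take
$\theta,\delta,s$ from Proposition \ref{Plocal} with $\eta_1$, and fix
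$\tau\in[t-\theta r,t-\theta r/2]$. Let $Y_i$ be the position at time $\tau$
of the best path from $(x_i,t-r)$ to $(x_i,t)$ that stays within $kd$ of
$x_i$. This is the unrestricted geodesic except with probability $Ce^{-ck}$.
Consider three bad events.
\begin{enumerate}
\item $\osc h>\lambda\sqrt d$.
\item Some backward geodesic from $I_i$ moves further than $kd$ from $x_i$
during $[t-r,t]$, or misses $(Y_i,\tau)$.
\item $Y_i\ne Y_i^\ep$.
\end{enumerate}
The first is $2$-local and has probability at most $Ce^{-c\lambda}$. The other
two are $(k+1)$-local, and by Proposition \ref{Plocal} they have probability
at most $\eta_1+Ce^{-ck}$. Let $\Gamma_i$ be the event that none of them
occurs, and that (1) and (2) do not occur for $\omega^\ep$ either. For each
bad event $\cB$ of the list,
\[
\E[F_iF_i^\ep1_\cB]\le\E[F_i^2]^{1/2}\,\E[F_i^21_\cB]^{1/2},
\]
and those for $\omega^\ep$ contribute the same amount by symmetry. By Lemma
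\ref{Louter}(a),
\[
\E[F_iF_i^\ep1_{\Gamma_i^c}]\le C\lambda^3\big(e^{-c\lambda}+k(\eta_1+e^{-ck})^{1/6}\big)\alpha_i .
\]
In view of Lemma \ref{Louter}(b), (c) and (\ref{alpha}), we can choose the
parameters so that
\begin{equation}\label{good}
\sum_i\|P_i\|_\ep^2\le2c_0^{-2}\sum_i\E[p(I_i)\,p^\ep(I_i)1_{\Gamma_i}]+\eta(d/L)^{1/2}.
\end{equation}

Put $q_y=\PP[\gamma(\tau)=y\mid\cF_t]=\E[\partial_{(y,\tau)}\Phi\mid\cF_t]$.
Then $\sum_y\|q_y\|_\ep^2$ is the probability that $\gamma$ and $\gamma^\ep$
agree at time $\tau$, when they are given independent futures after time $t$.
They do agree if, for some $i$, the event $\Gamma_i$ occurs and both paths are
in $I_i$ at time $t$. The intervals $I_i\subset J_i$ are disjoint. Replacing
$\gamma(t)$ by $x^*$ costs at most
$2\E[e^2]^{1/2}(\sum_i\E P_i^2)^{1/2}=O(L^{-5/8})$. Thus
\[
\sum_i\E[p(I_i)\,p^\ep(I_i)1_{\Gamma_i}]\le\sum_y\|q_y\|_\ep^2+o(L^{-1/2})
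\le\sum_y\|\partial_{(y,\tau)}\Phi\|_\ep^2+o(L^{-1/2}).
\]
Insert this into (\ref{good}) and average over $\tau$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{Pwide}]
Choose $k_0$ with $e^{-ck_0}\le\eta$ in Lemma \ref{Lup}, and apply Lemma
\ref{Llow} with $\eta k_0^{-4}$. Let $r\le\eta N$ be large. Sum over $t$,
using (\ref{crit}) for the first slab, which may be incomplete, and Lemma
\ref{Lder} for the overlaps. We find $s$ and $C_\eta$ such that
\begin{equation}\label{diff}
\cC(\ep)\le-C_\eta r^{-1/3}\cC'(\ep)+C\eta NL^{-1/2}+o(L^{-1/2}),\qquad\ep\le sr^{-1/3}.
\end{equation}
Put $\ep_r=sr^{-1/3}$, so that $\ep_{8r}=\ep_r/2$. Average (\ref{diff}) over
$[\ep_r/2,\ep_r]$. Since $\cC$ decreases,
\[
\cC(\ep_r)\le\frac{2C_\eta}s\big(\cC(\ep_{8r})-\cC(\ep_r)\big)+C\eta NL^{-1/2}+o(L^{-1/2}).
\]
Now average over the $M$ largest powers $r$ of $8$ not exceeding $\eta N$. The
differences telescope. All these $\ep_r$ are at most $KN^{-1/3}$, where
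$K=2^Ms\eta^{-1/3}$. By (\ref{crit}),
\[
\cC(KN^{-1/3})\le\Big(\frac{CC_\eta}{sM}+C\eta\Big)NL^{-1/2}+o(L^{-1/2}).
\]
Take $M$ large. As $\eta$ was arbitrary, the proposition follows.
\end{proof}

\section{A joint limit theorem}
\subsection{Point to point passage times}
Let $G_N$ and $y=y_N$ be as in Theorem \ref{T2}. Moving the endpoint by one
step changes $G_N$ by $o(N^{1/3})$ in $L^2$, so we may assume that $N$ is
even. Let $D$ be an even integer closest to $N^{2/3}$. We will show that the
wide system behaves like a translate of $G_N$ with probability of order
$(D/L)^{1/2}$.

Let $M$ be large and put $\rho(u)=M^2+|u|$. For even $z$ with $|z|\le L/2$,
define functions $\phi,\beta$ on $(2/D)\mathbb{Z}$ by
\begin{align*}
f(z+uD)-f(z)&=\sqrt D\,\big(\phi(u)-M\min(|u|,1)\big),\\
b(z+y+1+uD)-b(z+y+1)&=\sqrt D\,\big(\beta(u)-M\min(|u|,1)\big).
\end{align*}
We say that $(f,b)$ has a {\it peak} at $z$ if, for $|u|\le2L/D$,
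\begin{enumerate}
\item[(P1)] $|\phi(u)|,|\beta(u)|\le1/M$ when $|u|\le1$;
\item[(P2)] $\phi(u)+\beta(u)\le M+1-\rho(u)^{1/8}$ when $|u|\ge1$;
\item[(P3)] $\phi$ and $\beta$ oscillate by at most $\rho(u)^{1/20}$ on $[u,u+1]$.
\end{enumerate}

\begin{claim}\label{Cprob}
Let $\tilde b$ be an independent copy of $b$. If $M$ is large, there is a
$c_M>0$ such that, for large $N$ and then large $L$, both $(f,b)$ and
$(f,\tilde b)$ have a peak at $z$ with probability at least $c_M(D/L)^{3/2}$.
\end{claim}

\begin{proof}
By Donsker's theorem, (P1) for $f,b,\tilde b$ has probability bounded below in
terms of $M$. The increments beyond $u=1$ and beyond $u=-1$ are independent of
(P1) and of each other. So it is enough to prove a lower bound $c(D/L)^{3/4}$
on one side.

Consider the two walks as in Lemma \ref{Lcone} formed by the increments of
$f+b$ and $f+\tilde b$ beyond $u=1$. Put $v=M\sqrt D$, and let $\mathcal S$ be
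the event that both stay below $v$ for $8L$ steps. Then
$\PP[\mathcal S]\ge c(v^2/L)^{3/4}$ for large $L$, with $c$ independent of
$M$. Put $\rho_j=2^jM^2$ and $n_j=\rho_jD$, and let $n_{-1}=0$. On the steps in
$(n_{j-1},n_j]$ we have $\rho_j\le\rho(u)\le4\rho_j$, and only $n_j\le2L$ is
relevant. Given (P1) and $\mathcal S$, conditions (P2) and (P3) hold unless
one of the following happens for some $j$.

The first possibility is that, during the first $2n_j$ steps, one of
$f,b,\tilde b$ oscillates by more than $\frac13\sqrt D\rho_j^{1/20}$ on some
interval of length $D$, or by more than $\sqrt{n_j}\rho_j^{1/10}$ in all. This
has probability at most $C\rho_j\exp(-c\rho_j^{1/20})$. By the Markov property
at step $2n_j$, Lemma \ref{Lcone} and the Cauchy--Schwarz inequality, its
intersection with $\mathcal S$ has probability at most
$C\rho_j^{-1/5}(v^2/L)^{3/4}$.

The second is that this does not happen, but one of the two walks comes within
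$2\sqrt D\rho_j^{1/8}$ of $v$ at a step in $(n_{j-1},n_j]$. For $\mathcal S$
to occur, both walks must first survive $n_{j-1}$ steps, which has probability
at most $C2^{-3j/4}$. After its first close approach in this range, one walk
must rise by at most $2\sqrt D\rho_j^{1/8}$ in $n_j$ steps, which has
probability at most $C\rho_j^{-3/8}$. Finally both must survive from step
$2n_j$ on, starting at most $C\sqrt{n_j}\rho_j^{1/10}$ below $v$. This has
probability at most $C(n_j\rho_j^{1/5}/L)^{3/4}$. The product is again at most
$C\rho_j^{-1/5}(v^2/L)^{3/4}$.

The sum over $j$ is at most $CM^{-2/5}(v^2/L)^{3/4}$, which is less than
$\PP[\mathcal S]/2$ for large $M$.
\end{proof}

\begin{claim}\label{Cclose}
There are numbers $\eta_M\to0$ such that the following holds for large $N$ and
then large $L$. If $(f,b)$ has a peak at $z$, then
\[
U_{f,b}=f(z)+b(z+y+1)+G((z,0),(z+y,N))+\mathcal R,
\]
where $\mathcal R$ has $L^2$ norm at most $\eta_M\sqrt D$ with respect to
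$\omega$.
\end{claim}

\begin{proof}
Clearly $\mathcal R\ge0$. Consider paths from $z+uD$ to $z+y+1+u'D$, and put
$k=|u-u'|$. We measure their weights in units of $\sqrt D$, after subtracting
$f(z)+b(z+y+1)+2N$. By (\ref{allslopes}) and a union bound, the contribution
of $\omega$ is at most
\[
-k^2/8+C+Z(\rho(u')+k)^{1/20}
\]
for all $u,u'$, where $Z\ge0$ has an exponential tail, uniformly in $N,L,M$.

If $|u|,|u'|>1$, then by (P2) and (P3) the contribution of $f$ and $b$ is at
most
\[
-M+1-\rho(u')^{1/8}+(1+k)(\rho(u')+k)^{1/20}.
\]
The total is then at most $-M+C+CZ^2$. If exactly one of $|u|,|u'|$ exceeds
$1$, then (P1) and (P3) bound the contribution of $f$ and $b$ by
$-M+2+(1+k)(M^2+1+k)^{1/20}$. The total is then at most $-M+CM^{1/5}+CZ^2$. If
$M^{-1/2}\le\max(|u|,|u'|)\le1$, the total is at most
$-\sqrt M+CM^{1/5}+CZ^2$. Thus in all three cases it is at most
$-\sqrt M/2+CZ^2$, for large $M$.

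Let $X$ be the weight, in these units, of the geodesic from $(z,0)$ to
$(z+y,N)$ continued to $z+y+1$. Let $O_M$ be the oscillation of the rescaled
passage time over $|u|,|u'|\le2M^{-1/2}$. We have shown that
\[
\mathcal R/\sqrt D\le2/M+O_M+(CZ^2+|X|-\sqrt M/2)^+.
\]
The right side tends to zero in $L^2$ as $N\to\infty$ and then $M\to\infty$,
by the continuity of $\cL$ and Proposition \ref{Plpp}(a).
\end{proof}

\begin{proof}[Proof of Theorem \ref{T2}]
By the definition of $\Phi$,
\[
\cC(\ep)=\E\big[\Cov(U_{f,b},U^\ep_{f,\tilde b}\mid f,b,\tilde b)\big].
\]
Given the set of resampled sites, $U_{f,b}$ and $U^\ep_{f,\tilde b}$ are
increasing functions of independent variables, and their individual laws do
not depend on this set. So the conditional covariance is nonnegative by
Harris' inequality. If both pairs have a peak at $z$, then by Claim
\ref{Cclose} and $\Var G_N\le CD$ it is at least
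$\|G_N-\E G_N\|_\ep^2-C\eta_MD$.

Let $z$ run through the multiples of $4D$ in $[-L/2,L/2]$. The corresponding
events are disjoint, since at a peak $f(\cdot)+b(\cdot+y+1)$ is larger than at
all the other such points. Claim \ref{Cprob} gives
\[
\cC(\ep)\ge\tfrac15c_M(D/L)^{1/2}\big(\|G_N-\E G_N\|_\ep^2-C\eta_MD\big).
\]
Since $N\sim D^{3/2}$, Proposition \ref{Pwide} shows that for any $M$ and
$\eta$ there is a $K$ with
\[
\limsup_{N\to\infty}D^{-1}\|G_N-\E G_N\|^2_{KN^{-1/3}}\le C\eta_M+5\eta/c_M .
\]
Choose first $M$ and then $\eta$. By the Tracy--Widom limit, $\Var G_N\ge cD$.
As $\varphi_N$ decreases, (\ref{main}) follows.

Let $S$ be a random nonempty set with probabilities $\E(G_N)_S^2/\Var G_N$, so
that $\varphi_N(s)=\E(1-sN^{-1/3})^{|S|}$. The second inequality in
(\ref{poinc}) gives $\E|S|\le4N/\Var G_N\le CN^{1/3}$, and the lower bound
$e^{-Cs}$ follows from Jensen's inequality. Finally, $1-\varphi_N$ is concave
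and vanishes at $0$. Hence $1-\varphi_N(s)\ge(s/K)(1-\varphi_N(K))$ for
$s\le K$, and (\ref{main}) gives $\limsup\varphi_N(s)<1$.
\end{proof}

The last paragraph also shows that $N^{-1/3}|S|$ is tight in $(0,\infty)$.
Thus the variance of the PNG height is carried by interactions between of
order $N^{1/3}$ nucleation events.

\subsection{Weak convergence}

\begin{proof}[Proof of Theorem \ref{T1}]
Both marginals converge, so it is enough to identify the joint limit of
finitely many values $X_1,\dots,X_n$ of $\cL_N$ and the corresponding values
of $\cL_N^\ep$. By (\ref{poinc}), $\E(X_i-X_i^\ep)^2\le C\ep N^{1/3}$. This
gives (i).

In case (ii), Theorem \ref{T2} and translation invariance give
$\|X_i-\E X_i\|_\ep\to0$. Hence $\Cov(X_i,X_j^\ep)\to0$ for all $i,j$, by the
Cauchy--Schwarz inequality for the seminorm. We finish with an argument of
Newman \cite{Ne}. Let $\psi_1,\psi_2$ be bounded functions on $\mathbb{R}^n$
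that are $1$-Lipschitz in each variable. Then $\sum_iX_i\pm\psi_1(X)$ is
increasing in the weights, and so is $\sum_jX^\ep_j\pm\psi_2(X^\ep)$. Apply
Harris' inequality, given the set of resampled sites, to the four pairs of
signs. It follows that
\[
|\Cov(\psi_1(X),\psi_2(X^\ep))|\le\sum_{i,j}\Cov(X_i,X_j^\ep)\to0 .
\]
So $X$ and $X^\ep$ are asymptotically independent.
\end{proof}

\subsection{Transversal fluctuations}

\begin{proof}[Proof of Corollary \ref{C3}]
By (\ref{allslopes}), a union bound and the tightness of $H_N(0)$, the
probability that $|K_N|>T$ tends to zero as $T\to\infty$, uniformly in large
$N$. The same is true of $K_N^\ep$. The process $A(u)-u^2$ has a unique
maximizer almost surely. This was conjectured in \cite{Jo2} and proved in
\cite{CH}. The maximum and the maximizer over $[-T,T]$ are continuous at a
continuous function with a unique maximizer there. Now apply Theorem \ref{T1}
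and let $T\to\infty$.
\end{proof}

\end{document}
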